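# Ideals and syzygies of bounded-rank tensors are generated in bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, we prove that the ideal of tensors of border rank at most $k$ is generated in degree bounded in terms of $k$ alone, independently of the number and dimensions of the tensor factors. The same holds for the $p$-th syzygies for every $p$, and for every $\Delta$-scheme of bounded flattening rank. This settles the ideal-theoretic problem left open by Draisma and Kuttler and by Snowden. One step of the proof also shows that the ideal of the Gaussian $k$-factor model is finitely generated up to symmetry for every $k$.

## 1. Introduction

Let $V_1,\dots,V_n$ be finite-dimensional complex vector spaces and put $A=\operatorname{Sym}(V_1\otimes\cdots\otimes V_n)$. Let $\sigma_k\subseteq\operatorname{Spec}A$ be the variety of tensors of border rank at most $k$. It is the cone over the $k$-th secant variety of the Segre variety.

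### Previous results

- The ideal of $\sigma_1$ is generated by quadrics. Raicu [R] proved that the ideal of $\sigma_2$ is generated by cubics.
- For $\sigma_3$, Landsberg and Weyman [LW] found the ideal when $n=3$, and Qi [Q] found set-theoretic equations for all $n$.
- Draisma and Kuttler [DK2] proved that $\sigma_k$ is cut out *set-theoretically* in a degree depending only on $k$. They raised the corresponding problem for the ideal [DK2, §7].
- Snowden [Sn] proved that, *in each fixed degree*, the $p$-th syzygies of a $\Delta$-scheme form a finitely generated $\Delta$-module. He conjectured that only finitely many degrees occur under a boundedness hypothesis; see also [D2, §7].
- Sam [S1, S2] proved uniform degree bounds for secant varieties of Veronese embeddings. Laudone [L] treated Plücker embeddings and recorded the Segre case as open.

To our knowledge, no bound on the degrees of the generators, independent of $n$, was known for any $k\ge3$.

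### New results

**Theorem A.** *For all $k,p$ there is an integer $D(k,p)$ such that $\operatorname{Tor}^A_p(\mathbb C[\sigma_k],\mathbb C)$ is concentrated in degrees at most $D(k,p)$, for all $n$ and all $V_1,\dots,V_n$. In particular, the prime ideal of $\sigma_k$ is generated in degrees at most $D(k,1)$.*

A *$\Delta$-ideal* is a family of homogeneous ideals $I(V_1,\dots,V_n)\subseteq A_+$ that is compatible with linear maps and with permutations of the $V_i$, and satisfies
$$I(V_1,\dots,V_n\otimes V_{n+1})\subseteq I(V_1,\dots,V_n,V_{n+1}).$$
Call it *bounded* if, for some $r\ge1$, every $I(V_1,V_2)$ contains the $(r+1)\times(r+1)$ minors. The ideals of $\sigma_k$ form a bounded $\Delta$-ideal, so Theorem A is a special case of the next result.

**Theorem B.** *Every ascending chain of bounded $\Delta$-ideals stabilises. If $I$ is a bounded $\Delta$-ideal, then each $\operatorname{Tor}_p^A(A/I,\mathbb C)$ is concentrated in a finite set of degrees independent of $n$ and the $V_i$, and is a finitely generated $\Delta$-module.*

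The ideal of the $k$-state general Markov model on a tree is the sum of the ideals of its flattenings at internal vertices [DK1], and these flattenings are varieties $\sigma_k$. So that ideal is generated in degrees at most $D(k,1)$ for every tree.

The first step of our proof has a separate consequence.

**Theorem C.** *Let $\varphi:B\to B'$ be a homomorphism of finitely generated FI-algebras over a field of characteristic zero, with $B'$ generated in width at most one. Then $\ker\varphi$ is finitely generated.*

This proves, over such fields, a conjecture of Draisma, Eggermont, Farooq and Meier [DEFM], who proved its set-theoretic version. The monomial case is in [DEKL]. Applied to $\sigma_{st}\mapsto\sum_{l\le k}a_{sl}a_{tl}+\delta_{st}d_s$, it shows that the ideal of the Gaussian $k$-factor model is finitely generated up to symmetry. That was asked in [DSS], and was known for $k\le2$ [BD] and set-theoretically [D1].

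Our bounds are not explicit, and we make no claim in positive characteristic.

### Method

We start from the idea of Draisma and Oosterhof [DO]. They let the set of tensor factors vary functorially, and prove that the coordinate ring of tuples of rank-one tensors is Noetherian. The reason is that its monomials, the matrices with constant column sums, are well-quasi-ordered.

A secant variety is an image of such tuples rather than a subvariety, so their theorem does not apply directly. We reach their situation by degeneration. After filtering by powers of the ideal of $r\times r$ minors, the minors become coordinates. Outside boundedly many factors, such a minor behaves like a product of $r$ rank-one tensors.

Two further tools are needed. A Vandermonde rescaling (§2) handles the exceptional factors. A uniform Nullstellensatz (§4) removes the nilpotents that the degeneration creates.

## 2. Rank-one tensors with exceptional factors

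In this section $K$ is a field of characteristic zero. Finite sets are coloured with a fixed number $c$ of colours.

Fix commutative $K$-algebras $\mathcal O_0$ and $D$, and put $\mathcal O(S)=\mathcal O_0\otimes D^{\otimes S}$, ignoring colours. A tuple $\mathbf s\in S^b$ gives a homomorphism $\mathcal O([b])\to\mathcal O(S)$, written $\gamma\mapsto\gamma(\mathbf s)$. For $i\in[q]$, fix finite sets $\mathcal W_i\subset\mathcal O([1])$ and $\mathcal G_i\subset\bigsqcup_b\mathcal O([b])$. Write $b(\gamma)=b$ for $\gamma\in\mathcal O([b])$. Let $G_i(S)$ be the span of the products
$$\gamma(\mathbf s)\prod_{s\in S\setminus\mathbf s}w_s(s),\qquad \gamma\in\mathcal G_i,\quad w_s\in\mathcal W_i,$$
where $\mathbf s$ has distinct entries. Define the $\mathbb N^q$-graded algebra
$$R(S)=\bigoplus_{m\in\mathbb N^q}G_1(S)^{m_1}\cdots G_q(S)^{m_q}.$$

Fix also a coloured set $T_0$ and a finite-dimensional representation $W$ of a finite group $\Sigma$. Put
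$$\Lambda(S)=\bigoplus_{\iota:T_0\hookrightarrow S}\bigl(W^{\otimes(S\setminus\iota T_0)}\bigr)^\Sigma,\tag{2.1}$$
where $\iota$ runs over colour-preserving injections.

A *padding* along a colour-preserving injection $T\hookrightarrow S$ is a map
$$\Lambda(T)\otimes R_m(T)\to\Lambda(S)\otimes R_m(S),\qquad \lambda\otimes f\mapsto(\lambda\otimes\omega)\otimes f\prod_{s\in S\setminus T}e_s(s).$$
Here $\omega\in(W^{\otimes(S\setminus T)})^\Sigma$, and each $e_s$ is a product with $m_i$ factors from $\mathcal W_i$ for every $i$.

**Proposition 2.1.** *Families of $\mathbb N^q$-graded $R(S)$-submodules $L(S)\subseteq\Lambda(S)\otimes R(S)$ that are stable under paddings satisfy the ascending chain condition (ACC).*

The conclusion passes to finite direct sums and quotients. Steps 2 and 3 below adapt the Reynolds argument of [D1, Sn] and the Gröbner arguments of [DO, S1].

*Proof.* **Step 1: removing the distinctness condition.** Introduce variables $z_s$. Choose $u_1,\dots,u_n\in D[z]$ such that for every $\gamma\in\bigsqcup_i\mathcal G_i$, with $b=b(\gamma)$,
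$$\gamma(\mathbf s)\prod_{j<j'}(z_{s_j}-z_{s_{j'}})=\sum_{\alpha\in[n]^b}c_{\gamma,\alpha}\,u_{\alpha_1}(s_1)\cdots u_{\alpha_b}(s_b),\qquad c_{\gamma,\alpha}\in\mathcal O_0.\tag{2.2}$$
Such an identity for $\mathbf s=(1,\dots,b)$ implies the same identity for all tuples. Both sides vanish when $\mathbf s$ has a repeated entry.

Take variables $C_{\gamma,\alpha}$, $U_{i,j,s}$ for $j\in[n]$, $X_{i,w,s}$ for $w\in\mathcal W_i$, and $z_s$. For a monomial, let $d_\gamma$, $a_{is}$ and $x_{is}$ be its degrees in $C_{\gamma,\bullet}$, $U_{i,\bullet,s}$ and $X_{i,\bullet,s}$. Its multidegree $m$ is given by $m_i=\sum_{\gamma\in\mathcal G_i}d_\gamma$. Let $P(S)$ be the algebra spanned by the monomials satisfying, for all $i$ and $s$,
$$a_{is}+x_{is}=m_i,\qquad \sum_{s\in S}a_{is}=\sum_{\gamma\in\mathcal G_i}b(\gamma)d_\gamma .\tag{2.3}$$
The first equation is the constant-column-sum condition of [DO].

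Let the $i$-th factor of $\mathbf G=\mathrm{GL}_n^q$ act on the index $j$ of $U_{i,j,s}$, and dually on all indices $\alpha_j$ of $C_{\gamma,\alpha}$ for $\gamma\in\mathcal G_i$. By the first fundamental theorem of invariant theory, $P(S)^{\mathbf G}$ is spanned by products of the $X$'s, the $z$'s and the contractions
$$\sum_\alpha C_{\gamma,\alpha}U_{i,\alpha_1,s_1}\cdots U_{i,\alpha_b,s_b}.$$

Substitute $C_{\gamma,\alpha}\mapsto c_{\gamma,\alpha}$, $U_{i,j,s}\mapsto u_j(s)$ and $X_{i,w,s}\mapsto w(s)$. By (2.2), a product maps to zero if one of its tuples has a repeated entry. Otherwise, exactly $x_{is}$ of its $m_i$ contractions of type $i$ avoid $s$, and we can give one variable $X_{i,w,s}$ to each of them.

We therefore obtain a map $\phi:\Lambda\otimes P^{\mathbf G}\to\Lambda\otimes R[z]$, and it becomes surjective over the field $K(z_s:s\in S)$. It commutes with paddings, where in $P$ the $e_s$ are monomials in the $X$'s. The $K(z)$-span of $\phi(\phi^{-1}(L[z]))$ is $L\otimes K(z)$, so $\phi^{-1}(L[z])$ determines $L$. It now suffices to prove the ACC in $\Lambda\otimes P^{\mathbf G}$.

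**Step 2: removing the groups.** Define $\Lambda'$ by (2.1) without taking invariants, and allow arbitrary $\omega$ in paddings of $\Lambda'\otimes P$. Let $L\subseteq\Lambda\otimes P^{\mathbf G}$ be a stable family. The stable family $L'$ that it generates in $\Lambda'\otimes P$ is spanned by the elements $f\cdot\operatorname{pad}_{\omega,e}(l)$ with $f\in P$ and $l\in L$. The Reynolds operator of $\mathbf G\times\Sigma$ replaces $f$ and $\omega$ by their invariant parts. Hence $(L')^{\mathbf G\times\Sigma}=L$, and it suffices to prove the ACC in $\Lambda'\otimes P$.

**Step 3: a well-quasi-order.** Let $S$ be linearly ordered. A monomial of $\Lambda'(S)\otimes P(S)$ consists of an exponent vector for the $C$'s and a word indexed by $S$. The letter at $s$ records:

- the colour of $s$;
- a tag, which is an element of $T_0$ or of a fixed basis of $W$;
- the exponents of the variables with index $s$.

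Compare monomials lexicographically, first by tags, then by $C$-exponents, then by the exponents at successive positions. This is a well-order compatible with multiplication. Within one multidegree it is compatible with monomial paddings along increasing injections.

A strictly ascending chain would thus give an infinite sequence of leading monomials, none of which is a multiple of a padding of an earlier one. Pass to a subsequence in which each $m_i$ is either constant or at least doubles at every step. Call a position $s$ *exceptional* if $a_{is}>0$ for some constant $m_i$, or $a_{is}>m_i/2$ for some doubling $m_i$. By (2.3) the number of exceptional positions is bounded, so we may assume it is constant.

Higman's and Dickson's lemmas give an earlier monomial $\mu$, a later monomial $\mu'$, and an increasing injection between their positions. The injection preserves colours, tags and exceptionality, and all exponents weakly increase.

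An unmatched position $s$ of $\mu'$ is not exceptional and has its tag in $W$. It therefore satisfies $x'_{is}\ge m_i$ for all $i$, where $m$ is the multidegree of $\mu$. So some padding of $\mu$ divides $\mu'$. The quotient satisfies the linear equations (2.3) and lies in $P$. This is a contradiction. ∎

*Proof of Theorem C.* Write $B'$ as a quotient of $\mathcal O$, with $\mathcal O_0$ and $D$ polynomial rings. Choose finitely many generators of $B$, including $1\in B(\emptyset)$. Let $\Lambda$ be the free FI-module on them, and let $\mathcal G_1\subset\mathcal O$ consist of lifts of their images.

Take $c=q=1$, $\mathcal W_1=\{1\}$, $W=K$ and $\Sigma=1$. Paddings are then the FI-maps, and $R'=\bigoplus_m\varphi(\Lambda)^m$ is a quotient of $R$. By Proposition 2.1, the kernel of $\Lambda\otimes R'\to R'$ is finitely generated.

Let $J=\ker(\operatorname{Sym}\Lambda\to R')$. By the Koszul complex, the preceding kernel surjects onto $\operatorname{Tor}_1^{\operatorname{Sym}\Lambda}(R',K)=J/\Lambda J$. So $J$ is finitely generated. Since $1$ is among the generators, every element of $B$ has a homogeneous lift to $\operatorname{Sym}\Lambda$. Hence $J$ maps onto $\ker\varphi$. ∎

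## 3. Functors of tensor factors

From now on the ground field is $\mathbb C$, and points of a spectrum are closed points.

An object of the category $\Delta_c$ is a family $V=(V_s)_{s\in S}$ of finite-dimensional spaces indexed by a $c$-coloured finite set. For $J\subseteq S$, write $V|_J$ for the subfamily and $V_J=\bigotimes_{s\in J}V_s$, with $V_\emptyset=\mathbb C$. A morphism $(U_t)_{t\in T}\to V$ consists of:

- a map $\pi:S\to T\sqcup\{*\}$ such that each $\pi^{-1}(t)$ is nonempty and has the colour of $t$;
- linear maps $f_t:U_t\to V_{\pi^{-1}(t)}$;
- a tensor $\tau\in V_{\pi^{-1}(*)}$.

Morphisms compose by substitution. Thus $E(V)=V_S$ is a functor, on which a morphism acts by $u\mapsto(\bigotimes f_t)(u)\otimes\tau$.

A *module of degree $d$* is a functor $N$ from $\Delta_c$ to finite-dimensional spaces with two properties.

1. For fixed $\pi$, the action is a homogeneous polynomial of degree $d$ in each $f_t$ and in $\tau$.
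2. Suppose $\tau=\tau_0\otimes\tau_1$, where $\tau_1\in V_J$ and $J$ has the colour of $t$. Then the action is unchanged if we reassign $J$ to $t$ and replace $(f_t,\tau)$ by $(f_t\otimes\tau_1,\tau_0)$.

For $T\subseteq S$, a tensor $\tau\in V_{S\setminus T}$ defines a morphism $V|_T\to V$, the *insertion* of $\tau$. Write its action as $x\mapsto x\cdot\tau^{\otimes d}$. This extends linearly to $x\cdot\omega$ for
$$\omega\in\Gamma^d(V_{S\setminus T}):=(V_{S\setminus T}^{\otimes d})^{\mathfrak S_d}.$$
Call $N$ *small* if, for some $b$, every $N(V)$ is spanned by insertions from sets $T$ with $|T|\le b$. The module $E$ is small. The *shift* of $N$ by a family $U$ is $\operatorname{Sh}_UN(V)=N(U\sqcup V)$. A small module stays small when the colours are refined.

A polynomial functor of the $V_s$ is a sum of products of Schur functors. Call a functor on $\Delta_c$ *bounded* if, for some $n$, all partitions that occur have at most $n$ rows. Its subfunctors are then determined by their values at $V_s=\mathbb C^n$. Modules of degree $d$ are bounded, and so are tensor products of bounded functors.

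The next lemma is a version of the positivity of the Fejér kernel.

**Lemma 3.1.** *Let a group $\Sigma$ of order $L$ act unitarily on $H_1,\dots,H_L$. For a nonempty interval $I\subseteq[L]$, let $P_I$ be the orthogonal projection of $\bigotimes_aH_a$ onto the vectors fixed by $\Sigma$ acting on the factors in $I$. Then $\sum_IP_I\ge\frac12$.*

*Proof.* For $0\le a\le L$, let $u_a(\sigma)$ be the action of $\sigma$ on the first $a$ factors. Then
$$\frac1L\sum_{\sigma\in\Sigma}\Bigl(\sum_au_a(\sigma)\Bigr)^*\Bigl(\sum_au_a(\sigma)\Bigr)=(L+1)+2\sum_IP_I .$$
Each summand on the left is positive semidefinite, and $\sigma=1$ contributes $(L+1)^2/L$. ∎

In particular, the images of the $P_I$ span. Iterating gives a form of Noether's degree bound: for representations $W_s$ of $\Sigma$,
$$\bigotimes_{s\in J}W_s=\sum_{I\subseteq J,\ |J\setminus I|<|\Sigma|}\ \Bigl(\bigotimes_{s\in J\setminus I}W_s\Bigr)\otimes\Bigl(\bigotimes_{s\in I}W_s\Bigr)^\Sigma.\tag{3.1}$$

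**Lemma 3.2** (compare [Sn]). *Small modules satisfy the ACC. Their subquotients, tensor products and shifts are small.*

*Proof.* Evaluate a small module of degree $d$ at $V_s=\mathbb C^n$, with $n\ge d$. It becomes a quotient of a finite sum of modules (2.1), with $W=(\mathbb C^n)^{\otimes d}$ and $\Sigma=\mathfrak S_d$. Proposition 2.1 with $q=0$ gives the ACC for insertion-stable families of subspaces. In a submodule, apply this to the spans of insertions from at most $b$ factors, as $b$ grows. This shows that the submodule is small.

Now consider $(x\cdot\omega)\otimes(x'\cdot\omega')$, inserted from $T$ and $T'$ in modules of degrees $d$ and $d'$. Apply (3.1) with $J=S\setminus(T\cup T')$ and $\Sigma=\mathfrak S_{d+d'}$, then average over $\mathfrak S_d\times\mathfrak S_{d'}$. This writes the element as a sum of insertions from sets $S\setminus I$ of bounded size. For a shift, argue in the same way with $\Sigma=\mathfrak S_d$ and with $J$ the indices of $V$ outside $T$. ∎

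An *algebra* will mean a bounded functor $B$ from $\Delta_1$ to graded commutative algebras such that $B_0=\mathbb C$, each $B_d$ is small of degree $d$, and $B$ is generated in bounded degree.

A *$B$-module* is a sum $N=\bigoplus N_d$ of modules of degree $d$ on some $\Delta_c$, with a natural graded action of $B$. It is *finitely generated* if it is a quotient of a finite sum of modules $\Lambda\otimes B$ with $\Lambda$ small. Equivalently, all $N_d$ are small and $N$ is generated in bounded degree. Such a module is bounded. It is *Noetherian* if its submodules satisfy the ACC, and then they are all finitely generated.

A *stable subset* $Y\subseteq\operatorname{Spec}B$ is a family of closed subsets $Y(V)\subseteq\operatorname{Spec}B(V)$ that contain the vertex and are preserved by all morphisms. Its reduced coordinate algebra is $\mathbb C[Y]$.

## 4. A uniform Nullstellensatz

**Theorem 4.1.** *Let $N$ be a finitely generated $B$-module and $G\subseteq B_d$ a submodule. If $G(V)$ vanishes on the support of $N(V)$ for every $V$, then $G^mN=0$ for some $m$ independent of $V$.*

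*Proof.* It suffices to show that a power of $G$ kills each small $\Lambda\subseteq N$. Let $b$ be a smallness bound for both $G$ and $\Lambda$. By boundedness and the ordinary Nullstellensatz, there is $m_0\ge1$ such that $G^{m_0}N$ vanishes on all objects with at most $2b+c$ factors.

Suppose no power of $G$ kills $\Lambda$. Then there are arbitrarily long nonzero products
$$(\lambda\cdot\omega_0)\prod_{j=1}^m(\gamma_j\cdot\omega_j)\in N(V),\qquad\lambda\in\Lambda(V|_{T_0}),\quad\gamma_j\in G(V|_{T_j}),\quad|T_j|\le b.\tag{4.1}$$
Discarding factors $\gamma_j\cdot\omega_j$ keeps the product nonzero. By the Erdős–Rado sunflower lemma and the pigeonhole principle, we may assume, with $m$ still arbitrarily large, that
$$T_j=H\sqcup\{p_{j1},\dots,p_{je}\}\qquad(1\le j\le m).$$
Here the $p_{ji}$ are distinct, lie outside $T_0$, and have a colour depending only on $i$. Put $\Sigma=\mathfrak S_d^e$ and $L=|\Sigma|\le(d!)^b$.

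Choose Hermitian products on the $V_s$, and put $\mathcal H_j=\Gamma^d(V_{S\setminus T_j})$. As a function of $\omega_1,\dots,\omega_m$, the product (4.1) is a nonzero linear map $\Phi$ on $\bigotimes_j\mathcal H_j$. Fix a unit vector $\xi\perp\ker\Phi$.

For $J\subseteq[m]$, put $Q_i=\{p_{ji}:j\in J\}$. Let $\Sigma$ act on $V_{S\setminus T_j}^{\otimes d}$, with its $i$-th factor permuting the $d$ copies of $V_{Q_i\setminus\{p_{ji}\}}$. Let $P_{j,J}$ be the projection onto the invariants. It preserves $\mathcal H_j$, because the diagonal $\mathfrak S_d$ normalises this action. Note that $P_{j,J}$ depends only on $J\setminus\{j\}$.

**Upper bound.** We claim that for every $J$,
$$\sum_{j\in J}\langle\xi,P_{j,J}\xi\rangle\le m_0.\tag{4.2}$$
Assume $J\neq\emptyset$. Partition $S$ into the singletons of $H\cup T_0$, the sets $Q_i$, and the nonempty colour classes of what remains. Grouping the tensor factors accordingly gives an object $\bar V$ with at most $2b+c$ factors and a morphism $\bar V\to V$. The element $\lambda\cdot\omega_0$ comes from $\bar V$.

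For $j\in J$, the image of $P_{j,J}$ in $\mathcal H_j$ is spanned by the tensors $(\tau_0\otimes\tau_1\otimes\cdots\otimes\tau_e)^{\otimes d}$. Here $\tau_i\in V_{Q_i\setminus\{p_{ji}\}}$ for $i\ge1$, and $\tau_0$ involves the remaining factors. By property 2, inserting such a tensor into $\gamma_j$ gives an element that comes from $G(\bar V)$.

Since $G^{m_0}N(\bar V)=0$, the product of any $m_0$ of the commuting projections $P_{j,J}$, $j\in J$, has image in $\ker\Phi$. Being self-adjoint, it kills $\xi$. Decomposing $\xi$ into joint eigenvectors gives (4.2).

**Lower bound.** Give each $j\in[m]$ an independent uniform label in $[L]$. For an interval $I$, let $J_I$ be the set of $j$ whose label lies in $I$. For every $j$ and every labelling, Lemma 3.1 gives $\sum_IP_{j,J_I}\ge\frac12$. The event $j\in J_I$ has probability at least $1/L$ and is independent of $P_{j,J_I}$. There are at most $L^2$ intervals, so
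$$\frac m{2L}\le\mathbb E\sum_I\sum_{j\in J_I}\langle\xi,P_{j,J_I}\xi\rangle\le L^2m_0 .$$
This bounds $m$, a contradiction. ∎

Call a stable subset $Y\subseteq\operatorname{Spec}B$ *Noetherian* if, for every $c$, every finitely generated $B$-module supported in $Y$ is Noetherian.

**Corollary 4.2.** *A stable subset $Y$ is Noetherian if and only if $\Lambda\otimes\mathbb C[Y]$ is Noetherian for every $c$ and every small $\Lambda$. Thus the property depends only on $\mathbb C[Y]$. It passes to stable subsets and finite unions.*

*Proof.* Necessity is clear. For sufficiency, let $\mathfrak a$ be the ideal of $Y$, and let $E'=B_1\oplus\cdots\oplus B_e$ generate $B$. The kernel of $E'\otimes\mathbb C[Y]\to\mathbb C[Y]$ is generated in bounded degree. It surjects onto $\operatorname{Tor}_1^{\operatorname{Sym}E'}(\mathbb C[Y],\mathbb C)$, which surjects onto $\mathfrak a/B_+\mathfrak a$. So $\mathfrak a$ is generated in bounded degree.

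If $N$ is finitely generated and supported in $Y$, Theorem 4.1 gives $\mathfrak a^mN=0$ for some $m$. Each $\mathfrak a^jN/\mathfrak a^{j+1}N$ is a finitely generated $\mathbb C[Y]$-module, so $N$ is Noetherian. For unions, use $\mathbb C[Y\cup Y']\subseteq\mathbb C[Y]\oplus\mathbb C[Y']$. ∎

## 5. Marking boundedly many factors

A *system* in $\operatorname{Spec}B$ consists of closed subsets $Y_H(V)\subseteq\operatorname{Spec}B(V)$ for $H\subseteq S$, each containing the vertex, such that every morphism $U\to V$ maps $Y_H(V)$ into $Y_{\pi(H)\setminus\{*\}}(U)$. For a family $U$ indexed by $H$, the rule $Y_U(V)=Y_H(U\sqcup V)$ defines a stable subset of $\operatorname{Spec}\operatorname{Sh}_UB$.

**Proposition 5.1.** *If $Y_U$ is Noetherian for every $U$ with at most $h$ factors, then $Y^{\le h}=\bigcup_{|H|\le h}Y_H$ is Noetherian.*

*Proof.* Use induction on $h$, the case $h=0$ being the hypothesis. Put $Z_*=Y^{\le h-1}$ and $Z_s=\bigcup_{H\ni s,\,|H|\le h}Y_H$. Morphisms map $Z_s$ into $Z_{\pi(s)}$. By induction $Z_*$ is Noetherian. So is $Z_0(U_0\sqcup-)$, for any single space $U_0$ with index $0$.

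Let $F\subseteq\Lambda\otimes\mathbb C[Y^{\le h}]$ consist of the elements vanishing on $Z_*$. It suffices to show that $F$ is Noetherian.

Regard an object of $\Delta_{2c}$ as an object $V$ of $\Delta_c$ together with a subset $S^+\subseteq S$. For a submodule $L\subseteq F$ and a coloured space $U_0$, put
$$\operatorname{in}(L)(V,S^+)=\{u|_{Z_0}:u\in L(U_0\sqcup V),\ u|_{Z_s}=0\text{ for all }s\in S^+\}.$$
A morphism of $\Delta_{2c}$ sends $S^+$ into $T^+\cup\{*\}$. Hence $\operatorname{in}(L)$ is a submodule of the Noetherian module $\operatorname{Sh}_{U_0}\Lambda\otimes\mathbb C[Z_0]$ on $\Delta_{2c}$.

This construction is functorial in $U_0$. By boundedness, it is determined by the case $U_0=\mathbb C^n$ for one $n$. So along an ascending chain of submodules $L$, the modules $\operatorname{in}(L)$ stabilise simultaneously for all $U_0$ and all colours.

Suppose that $L\subseteq L'$ have the same initial modules, and let $u\in L'(V)$. Order $S$ and take the largest $s$ with $u|_{Z_s}\ne0$. Using $U_0=V_s$ and $S^+=\{t:t>s\}$, subtract an element of $L(V)$ so that $u$ vanishes on $Z_t$ for all $t\ge s$. Repeating this reduces $u$ to zero. Hence $L=L'$. ∎

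## 6. Tensors of bounded flattening rank

Fix a finite-dimensional space $M$. For $\theta\in(M\otimes V_S)^*$ and $J\subseteq S$, let $\operatorname{rk}(J)$ be the rank of $\theta$ as a bilinear form on $V_J\times(M\otimes V_{S\setminus J})$. Let $Y_r(M)(V)$ be the set of $\theta$ with $\operatorname{rk}(J)\le r$ for all $J$.

For $r\ge1$, let $C_r(M)(V)\subseteq Y_r(M)(V)$ be the closure of the set of tensors
$$\theta\Bigl(x\otimes\bigotimes_sv_s\Bigr)=\ell\Bigl(x,\prod_sg_s(v_s)\Bigr).\tag{6.1}$$
Here $\mathcal A$ is a commutative unital $\mathbb C$-algebra of dimension $r$, the maps $g_s:V_s\to\mathcal A$ are linear, and $\ell$ is a bilinear form on $M\times\mathcal A$. Write $g:V_J\to\mathcal A$ for the product of the $g_s$, $s\in J$.

Both families are preserved by morphisms. By the Cauchy formula, their coordinate rings involve only partitions with at most $r$ rows. These rings are therefore algebras in the sense of §3.

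The sets
$$Y_H(V)=Y_r(M)(V)\cap C_r(M\otimes V_H)(V|_{S\setminus H})\tag{6.2}$$
form a system. Indeed, under a morphism we use the maps $g\circ f_t$ for $t\notin\pi(H)$ and absorb all other factors into $\ell$.

The following lemma is a variant of the contraction lemma of [DK2].

**Lemma 6.1.** *Let $\theta\neq0$, let $v_s\in V_s$ be general, and let $\operatorname{rk}(J)=\rho$. There are $J_0\subseteq J$ and $J_1\subseteq S\setminus J$, each of size at most $\rho$, such that evaluating $\theta$ at the $v_s$ for $s\notin J_0\cup J_1$ leaves a form of rank $\rho$ on $V_{J_0}\times(M\otimes V_{J_1})$.*

*Proof.* Let $F\subseteq V_J^*$ be the $\rho$-dimensional image of the flattening. Let $K_v(J_0)\subseteq F$ be the kernel of evaluation at the $v_s$, $s\in J\setminus J_0$.

Suppose that $K_v(J_0\cup\{s\})=K_v(J_0)$ for all $s$. Then $K_v(J_0)$ is unchanged when one $v_s$ is replaced by another general vector. So it is independent of the general $v$. Its elements vanish on a dense set of pure tensors, so it is zero.

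We can thus make the kernel zero by adding at most $\rho$ indices. The same argument applies to the image of the transposed flattening. ∎

The commutativity argument in the next proof is in the spirit of Strassen's equations.

**Proposition 6.2.** *For the system (6.2), $Y_r(M)=\bigcup_{|H|\le3r^2}Y_H$.*

*Proof.* Let $0\ne\theta\in Y_r(M)(V)$. The number $\rho(H)=\max_{J\subseteq S\setminus H}\operatorname{rk}(J)$ lies in $[1,r]$ and weakly decreases as $H$ grows. So there is $H_0$, with $|H_0|\le3r(r-1)$, such that adding at most $3r$ indices does not change $\rho:=\rho(H_0)$.

Apply Lemma 6.1 to a set $J\subseteq S\setminus H_0$ of rank $\rho$. Put $H=H_0\cup J_0\cup J_1$ and $S'=S\setminus H$. Write $\theta(x,\psi,x')$ with $x\in V_{J_0}$, $\psi\in V_{S'}$ and $x'\in M\otimes V_{H\setminus J_0}$. Write $v_I=\bigotimes_{s\in I}v_s$.

Let $F=V_{J_0}/\{x:\theta(x,\cdot,\cdot)=0\}$. It has dimension $\rho$, and $x\mapsto\theta(x,v_{S'},\cdot)$ is injective on it. For $I\subseteq S'$ we have $\operatorname{rk}(J_0\cup I)\le\rho$. Hence there is a unique linear map $\mu_I:V_I\to\operatorname{End}F$ with
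$$\theta(x,\psi\otimes\cdot,\cdot)=\theta(\mu_I(\psi)x,\ v_I\otimes\cdot,\cdot).$$
Its image $\mathcal A_I$ has dimension $\operatorname{rk}(I)$. Uniqueness gives $\mu_I(v_I)=1$ and, for disjoint $I$ and $I'$,
$$\mu_{I\cup I'}(\psi\otimes\psi')=\mu_I(\psi)\mu_{I'}(\psi')=\mu_{I'}(\psi')\mu_I(\psi).$$
So every $\mathcal A_I$ lies in $\mathcal A:=\mathcal A_{S'}$, which has dimension at most $\rho$.

Since $\rho(H)=\rho$, Lemma 6.1 gives $I\subseteq S'$ with $|I|\le r$ and $\mathcal A_I=\mathcal A$. Since $\rho(H\cup I)=\rho$, we also have $\mathcal A_{S'\setminus I}=\mathcal A$. The displayed identity now shows that $\mathcal A$ is a commutative algebra.

Thus $\theta$ has the form (6.1) over $M\otimes V_H$, with $g_s=\mu_{\{s\}}$ and $\ell(x\otimes x',a)=\theta(ax,v_{S'},x')$. Finally, replace $\mathcal A$ by $\mathcal A\times\mathbb C^{r-\rho}$, extending $g_s$ and $\ell$ by zero. ∎

## 7. Algebras of maximal minors

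Let $G\subseteq\mathbb C[C_r(M)]_r$ be the span of the $r\times r$ minors of all flattenings. It is a submodule, so it is small. Let $Q_r(M)$ be the subalgebra it generates. A *minor algebra* is a finite tensor product
$$B=\bigotimes_{i=1}^q\operatorname{Sh}_{U_i}Q_{r_i}(M_i),\qquad q\ge0,$$
for families $U_i$. It is $\mathbb N^q$-graded, with the generators $G_i$ of the $i$-th factor in the $i$-th unit multidegree. Shifts of minor algebras are minor algebras.

**Theorem 7.1.** *The spectrum of a minor algebra is Noetherian.*

### 7.1. A finite cover

Consider the affine variety of tuples $(\mathcal A,\chi_1,\dots,\chi_r,\ell,(g_s))$. Here $\mathcal A$ is a commutative unital algebra structure on $\mathbb C^r$, and $\ell$ and the $g_s$ are as in (6.1). The $\chi_l:\mathcal A\to\mathbb C$ are homomorphisms such that
$$\operatorname{Nm}(a):=\det(\text{multiplication by }a)=\prod_l\chi_l(a).$$
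Such homomorphisms exist by simultaneous triangularisation.

A morphism of $\Delta_1$ acts by replacing the $g_s$ with the $g\circ f_t$, and $\ell$ with $\ell(\cdot,g(\tau)\cdot)$. The group $\mathfrak S_r$ permutes the $\chi_l$. By (6.1), $\mathbb C[C_r(M)]$ embeds in the $\mathfrak S_r$-invariant functions on this variety.

Every flattening factors through $\mathcal A$. So an $r\times r$ minor is the product of a determinant of $r$ vectors in $\mathcal A$ and a determinant of $r$ vectors in $\mathcal A^*$. It follows that:

$(*)$ *Multiplying one $g_s$, or the second argument of $\ell$, by $a\in\mathcal A$ multiplies every minor by $\operatorname{Nm}(a)$.*

Given $B$, let $\mathcal O\supseteq B$ be the tensor product of the shifted coordinate rings of these varieties, and let $\Pi=\prod_i\mathfrak S_{r_i}$. For $T\subseteq S$, regard $\mathcal O(V|_T)$ as a subring of $\mathcal O(V)$. For $\tau\in V_J$, define in the $i$-th factor
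$$x_{il}(\tau)=\chi_l(g(\tau)),\qquad\nu_i(\tau)=\prod_lx_{il}(\tau).$$
Each $x_{il}$ is a rank-one tensor, because $\chi_l$ is multiplicative. By $(*)$, the insertion of $\tau$ acts in multidegree $m$ of $B$ as multiplication by $\nu(\tau)^m=\prod_i\nu_i(\tau)^{m_i}$.

Let $E_i(J)$ be the span of the products $\prod_{s\in J}\prod_lx_{il}(v_{ls})$ with $v_{ls}\in V_s$. It contains $\nu_i(\tau)$ for all $\tau\in V_J$. Put
$$\tilde G_i(V)=\sum_{T\subseteq S}G_i(V|_T)\,E_i(S\setminus T),\qquad\tilde B=\mathbb C[\tilde G_1,\dots,\tilde G_q]\subseteq\mathcal O .$$
Since $G_i$ is small, sets $T$ of bounded size suffice in this sum.

The spaces $\tilde G_i$ are preserved by morphisms and by $\Pi$. Their elements also satisfy $(*)$, which gives properties 1 and 2 of §3. They are small by (3.1), applied to $W_s=V_s^{\otimes r_i}$. Since $\mathcal O$ is bounded, $\tilde B$ is an algebra in the sense of §3.

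Evaluated at $V_s=\mathbb C^n$, the algebra $\tilde B$ is an algebra $R$ as in §2. Take for $\mathcal W_i$ a finite spanning set of $E_i([1])$, and for $\mathcal G_i$ bases of $G_i$ on boundedly many factors.

**Lemma 7.2.** *(a) $\tilde B$ is a finitely generated $B$-module.*

*(b) Let $\gamma\in G_i(V|_T)$ and $y\in\operatorname{Spec}B(V)$. If $\gamma\nu_i(\tau)$ is nonzero at $y$ for some $\tau\in V_{S\setminus T}$, then it is nonzero at $y$ for a general pure $\tau$.*

*Proof.* Let $\tilde y\in\operatorname{Spec}\tilde B(V)$, and consider the multilinear form
$$(v_{ls})\mapsto\Bigl(\gamma\prod_{l,s}x_{il}(v_{ls})\Bigr)(\tilde y).$$
The $2\times2$ minors of its flattenings vanish, because they vanish identically in $\mathcal O$. So it is a scalar times a product of linear forms. If it is nonzero, then it is nonzero at $v_{ls}=v_s$ for general $v_s$.

Hence $\tilde G_i$ vanishes wherever $G_i$ does. By Theorem 4.1, $\tilde B/B_+\tilde B$ is concentrated in bounded degree, which proves (a). Every $y$ therefore lifts to some $\tilde y$, and (b) follows. ∎

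### 7.2. Descent from the cover

Let $Z_{i,H}(V)\subseteq\operatorname{Spec}B(V)$ be the common zero locus of all $\gamma\nu_i(\tau)$ with $\gamma\in G_i(V|_T)$, $\tau\in V_{S\setminus T}$ and $T\cap H=\emptyset$. For each $i$ this is a system, since a morphism takes an insertion from $T$ to an insertion from $\pi^{-1}(T)$. Assume $q\geq1$, and put
$$h=\max_ir_i,\qquad Z=\bigcup_i\bigcup_{|H|\le h}Z_{i,H}.$$

**Lemma 7.3.** *Let $Y\subseteq\operatorname{Spec}B$ be a stable subset whose ideal $\mathfrak a$ is multigraded. If $Y\cap Z$ is Noetherian, then so is $Y$.*

*Proof.* Let $\Lambda$ be small of degree $d$. Passing to lexicographically leading multigraded components preserves strict inclusions of submodules. So it suffices to prove the ACC for multigraded submodules $N$ with $\Lambda\otimes\mathfrak a\subseteq N\subseteq\Lambda\otimes B$.

**Step 1: extension.** Let $u\in N(V|_T)$ have multidegree $m$, let $\tau\in V_{S\setminus T}$, and let $e\in\prod_iE_i(S\setminus T)^{m_i}$. Write $u[\tau,e]\in(\Lambda\otimes\tilde B)(V)$ for the result of inserting $\tau$ in the factor $\Lambda$ and multiplying the other factor by $e$. Let $\hat N(V)$ be the $\tilde B(V)$-module generated by all $u[\tau,e]$.

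Then $\hat N$ contains $N$. It is preserved by $\Pi$, by morphisms and by paddings, since each of these sends $u[\tau,e]$ to a sum of elements of the same form. By boundedness and Proposition 2.1, the modules $\hat N$ satisfy the ACC.

Apply this to the submodules of $N$ generated in degrees at most $j$, for $j=0,1,\dots$. Paddings preserve degree, so $\hat N$ is generated over $\tilde B$ in bounded degree. By Lemma 7.2(a), $\hat N$ and its direct summand $\hat N^\Pi$ are finitely generated over $B$.

**Step 2: $\hat N^\Pi/N$ is supported in $Z$.** Let $y\in\operatorname{Spec}B(V)\setminus Z(V)$. A subscript $y$ will denote localisation as a $B(V)$-module. Choose general $v_s\in V_s$. By Lemma 7.2(b), for each $i$ and each $H$ with $|H|\le h$, there are $T$ disjoint from $H$ and $\gamma\in G_i(V|_T)$ such that $\gamma\nu_i(v_{S\setminus T})$ is a unit of $B_y$.

Taking $H=\{s\}$ shows that every $x_{il}(v_s)$ is a unit of $\mathcal O_y$. Let $\Xi\subseteq\mathcal O_y$ be the $\mathbb C$-algebra generated by the ratios
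$$\xi_{il}(w)=x_{il}(w)/x_{il}(v_s),\qquad w\in V_s,\quad s\in S.$$

We claim that $\Xi^\Pi\subseteq B_y$. Take $H,T,\gamma$ as above and vectors $w_s\in V_s$ for $s\in H$. Put
$$\tau=v_{S\setminus T}+\sum_{s\in H}w_s\otimes v_{S\setminus(T\cup\{s\})}.$$
Then
$$\prod_{l=1}^{r_i}\Bigl(1+\sum_{s\in H}\xi_{il}(w_s)\Bigr)=\frac{\gamma\nu_i(\tau)}{\gamma\nu_i(v_{S\setminus T})}\in B_y .$$
As a polynomial in the $w_s$, the left side has the elementary multisymmetric polynomials in the factors $H$ as its coefficients. Every elementary multisymmetric polynomial involves at most $r_i\le h$ factors, so all of them arise this way. In characteristic zero they generate the ring of multisymmetric polynomials [W, Ch. II]. This proves the claim.

Now let $T$ be arbitrary. The ratio $\nu(\tau)^m/\nu(v_{S\setminus T})^m$ lies in $\Xi^\Pi\subseteq B_y$. It equals $1$ at $\tau=v_{S\setminus T}$, so it is a unit for general $\tau$. Also $e/\nu(v_{S\setminus T})^m\in\Xi$. For general $\tau$ we get
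$$u[\tau,e]=\frac{e}{\nu(\tau)^m}\;u[\tau,\nu(\tau)^m]\in\Xi\,N_y,$$
because $u[\tau,\nu(\tau)^m]$ is the ordinary insertion of $\tau$ into $u$.

General tensors $\tau^{\otimes d}$ span $\Gamma^d(V_{S\setminus T})$, so $u[\tau,e]\in\Xi N_y$ for all $\tau$. In the same way $\tilde B_y\subseteq\Xi B_y$. Therefore $\hat N_y\subseteq\Xi N_y$. Averaging over $\Pi$ gives $\hat N^\Pi_y=N_y$.

**Step 3: chains.** Let $N_1\subseteq N_2\subseteq\cdots$ be a chain. By Step 1 we may assume that $\hat N_j=\hat N_1$ for all $j$. Let $F$ be the image of $\hat N_1^\Pi$ in
$$(\Lambda\otimes\tilde B)/(N_1+\Lambda\otimes\mathfrak a\tilde B).$$
It is finitely generated over $B$, killed by $\mathfrak a$, and supported in $Z$. So it is Noetherian.

The ideal $\mathfrak a$ is radical and $B\subseteq\tilde B$ is finite, so $\mathfrak a\tilde B\cap B=\mathfrak a$. Hence the chain $N_j/N_1$ embeds in $F$, and it stabilises. ∎

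*Proof of Theorem 7.1.* We prove that every stable subset $Y$ with multigraded ideal, in the spectrum of any minor algebra, is Noetherian.

Let $w_i(Y)$ be the least $w\ge0$ with the following property: at each point of $Y(V)$ where $G_i(V)$ does not vanish, some $\gamma\nu_i(\tau)$ with $\gamma\in G_i(V|_T)$ and $|T|<w$ is nonzero. This number is finite because $G_i$ is small. Use induction on $q$, and then on $\sum_iw_i(Y)$.

The case $q=0$ is Lemma 3.2. If some $w_i(Y)=0$, then $G_i$ vanishes on $Y$ and we can drop the $i$-th factor of $B$.

Otherwise, fix $i$ and a family $U$ indexed by $H$, and consider
$$Y'=(Y\cap Z_{i,H})(U\sqcup-)\subseteq\operatorname{Spec}\operatorname{Sh}_UB .$$
By Lemma 7.2(b), a nonvanishing element $\gamma\nu_j(\tau)$ inserted from $T$ can be chosen with $\tau$ pure. It is then also an insertion from $T\cup H$, which counts as $|T\setminus H|$ factors after shifting. So $w_j(Y')\le w_j(Y)$ for all $j$. For $j=i$ the set $T$ must meet $H$, so $w_i(Y')<w_i(Y)$.

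By induction $Y'$ is Noetherian. Proposition 5.1 shows that $Y\cap Z$ is Noetherian, and Lemma 7.3 then shows that $Y$ is. ∎

## 8. Proof of Theorems A and B

**Theorem 8.1.** *For all $r$ and $M$, and every minor algebra $B$, the stable set $Y_r(M)\times\operatorname{Spec}B$ is Noetherian.*

*Proof.* Use induction on $r$. Since $Y_0(M)=\{0\}$, the case $r=0$ is Theorem 7.1.

Let $r\ge1$. We first treat $C_r(M)\times\operatorname{Spec}B$. Put $B'=\mathbb C[C_r(M)]\otimes B$, and let $\mathfrak g\subseteq B'$ be the ideal generated by the $r\times r$ minors in the first factor. For a finitely generated $B'$-module $N$, consider
$$\operatorname{gr}N=\bigoplus_j\mathfrak g^jN/\mathfrak g^{j+1}N.$$
It is a module over $(B'/\mathfrak g)\otimes Q_r(M)$, where the generators of $Q_r(M)$ raise $j$ by one. It is generated by $N/\mathfrak gN$, so it is finitely generated.

The reduced spectrum of this algebra is a stable subset of
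$$Y_{r-1}(M)\times\operatorname{Spec}\bigl(B\otimes Q_r(M)\bigr).$$
By induction and Corollary 4.2, $\operatorname{gr}N$ is Noetherian. The filtration is finite in each degree, so $N$ is Noetherian. Thus $C_r(M)\times\operatorname{Spec}B$ is Noetherian for all $M$ and $B$.

Now take the product of the system (6.2) with $\operatorname{Spec}B$. After shifting by a family $U$ indexed by $H$, its member for $H$ lies in $C_r(M\otimes U_H)\times\operatorname{Spec}\operatorname{Sh}_UB$, and so is Noetherian. Propositions 5.1 and 6.2 complete the induction. ∎

*Proof of Theorem B.* Let $I$ be a bounded $\Delta$-ideal, and set $I=0$ on the empty family. A morphism of $\Delta_1$ with nonempty source acts on $A=\operatorname{Sym}E$ as a composite of linear maps, permutations and splittings of factors. So $I$ is preserved by $\Delta_1$.

The ideal $I$ contains the $(r+1)\times(r+1)$ minors of all flattenings. Hence $A/I$ is bounded by the Cauchy formula, and its reduced spectrum is a stable subset of $Y_r(\mathbb C)$. By Theorem 8.1 and Corollary 4.2, every finitely generated $A/I$-module is Noetherian. Applied to $A/I$ itself, this gives the chain condition.

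By the Koszul complex, $\operatorname{Tor}_p^A(A/I,\mathbb C)$ is a subquotient of $\bigwedge^pE\otimes A/I$, so it is finitely generated. It is killed by $A_+$, so it is concentrated in finitely many degrees. Each graded piece is small, and is therefore a finitely generated $\Delta$-module. ∎

Theorem A is the case $I=I(\sigma_k)$. These ideals are defined over $\mathbb Q$ and Tor commutes with field extension, so Theorem A holds over every field of characteristic zero.
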